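```latex
\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
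\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Lyapunov spectrum of the stochastic Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute all Lyapunov exponents of the stochastic Burgers equation and of the stochastic heat equation with space-time white noise on a circle. For length $L$ and noise intensity $\beta$, the $k$-th exponent of the Burgers equation is that of the heat equation lowered by exactly $k\beta^2/L$. The exponents therefore have an explicit density per unit length as $L\to\infty$, which solves Ruelle's problem on the large volume limit for this equation. We also prove the replica formula of Emig and Kardar for the free energy of non-intersecting directed polymers at positive density. The proof uses an explicit invariant measure on the positive Grassmannian for a lattice approximation, together with total positivity and Galilean invariance.
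\end{abstract}

\section{Introduction}

We study the linearization of the stochastic Burgers equation
\begin{equation}\label{SBE}
\partial_t u=\tfrac12\partial_x^2u+\tfrac12\partial_x(u^2)+\beta\,\partial_x\xi,\qquad x\in\T=\R/L\Z,
\end{equation}
along its stationary solution of mean zero, where $\xi$ is a space-time white noise. Solutions are understood in the Hopf--Cole sense \cite{BG}, that is, $u=\partial_x\log Z$ where $Z$ solves the It\^o equation
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+\beta Z\xi .
\end{equation}

In 1982 Ruelle \cite{Ru} proposed that the Lyapunov exponents of a spatially extended system, in particular of a viscous fluid, should have a density per unit volume as the volume tends to infinity. He and Lieb \cite{Lieb} proved upper bounds for the Navier--Stokes equations. A limit is harder to obtain, because it requires lower bounds for all exponents and time goes to infinity first. Sinai \cite{Si96} treated particle systems with the two limits taken in the opposite order. Newman \cite{New} found the limit for products of rotation invariant random matrices, which have no spatial structure. For stochastic fluid equations, it took until \cite{HPRY} to show that the top exponent of the two-dimensional Navier--Stokes equations is not $-\infty$; see also \cite{PSR}.

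For the Burgers equation, solutions driven by the same noise are known to synchronize \cite{Si91}, and for \eqref{SBE} they do so exponentially fast \cite{Ros}. The proof in \cite{Ros} uses a contraction of the cone of positive functions and does not give the value of the rate. The top exponent of \eqref{SHE} is known to be $-\beta^2/(2L)-\beta^4/24$, see \cite{BD} and the survey \cite{GK}. The rigorous derivation relies on the invariance of the Brownian bridge, which carries no information on the lower exponents.

The sum of the first $k$ exponents of \eqref{SHE}, with antiperiodic boundary conditions if $k$ is even, is the free energy of $k$ non-intersecting directed polymers on a cylinder. When $k$ is proportional to $L$ this is a standard model of a planar vortex glass. Kardar \cite{Kar} and Emig and Kardar \cite{EK} studied it by the non-rigorous replica Bethe ansatz, which predicts a free energy that is a cubic polynomial in the density. Non-intersecting continuum polymers on the line were constructed in \cite{OW}, and a stationary state for them was found in \cite{BLD}. On the circle, \cite{CGS} describes the joint stationary law of solutions of \eqref{SBE} with different means. To our knowledge the prediction has not been proved, and no exponent of \eqref{SHE} beyond the first has been computed rigorously.

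Our results, Theorem \ref{main}, Corollary \ref{polymer} and Theorem \ref{burgers}, are summarized as follows.

\begin{theorem}[Main results]\label{intro}
Let $L,\beta>0$. The Lyapunov exponents of \eqref{SHE} are
\[
\lambda_k=-\frac{2\pi^2}{L^2}\Big\lfloor\frac k2\Big\rfloor^2-\frac{(2k-1)\beta^2}{2L}-\frac{\beta^4}{24},\qquad k\ge1,
\]
and those of \eqref{SBE} are
\[
\chi_k=-\frac{2\pi^2}{L^2}\Big\lceil\frac k2\Big\rceil^2-\frac{k\beta^2}{L},\qquad k\ge1 .
\]
In particular both spectra are simple, and for every $s\ge0$
\begin{equation}\label{density}
\lim_{L\to\infty}\frac1L\,\#\{k:\chi_k\ge-s\}=\frac{\sqrt{\beta^4+2\pi^2s}-\beta^2}{\pi^2}.
\end{equation}
The free energy per unit area of non-intersecting polymers of density $\rho$ equals $-\frac{\pi^2}{6}\rho^3-\frac{\beta^2}{2}\rho^2-\frac{\beta^4}{24}\rho$.
\end{theorem}

We approximate \eqref{SHE} by the O'Connell--Yor system \cite{OY} on a ring of $N$ sites. For one choice of boundary condition, depending on the parity of $k$, the Doss--Sussmann transformation shows that this system acts on $k$-vectors by positive matrices. The central observation, Proposition \ref{invariant}, is that the induced diffusion of $k$-planes has an explicit invariant measure. Its potential is the superpotential of Marsh and Rietsch \cite{MR} from the mirror symmetry of Grassmannians. The sum of the first $k$ exponents is then the logarithmic derivative of a Wronskian (Theorem \ref{lattice}), whose limit can be computed.

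Two difficulties remain. First, sums of Lyapunov exponents are in general only upper semicontinuous under approximation. We prove the missing inequality from positivity and Ehrhard's inequality. Second, periodic boundary conditions give positive matrices only for odd $k$. To reach even $k$ we let the boundary condition depend on a complex parameter. Total positivity makes the sum of exponents harmonic in a strip, and Galilean invariance determines the harmonic function.

The following example shows that the spatial dependence of the noise is responsible for the gaps in the spectrum.

\begin{example}
Replace $\xi$ in \eqref{SHE} by its spatial mean $L^{-1/2}\dot B$, where $B$ is a Brownian motion. Then $\exp(-\beta L^{-1/2}B_t+\beta^2t/2L)Z$ solves the heat equation, so every exponent is lowered by the same amount $\beta^2/2L$. The gap between the first two remains $2\pi^2/L^2$. With the full noise it is $2\pi^2/L^2+\beta^2/L$, which is of a larger order as $L\to\infty$.
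\end{example}

Section \ref{sec2} introduces the equations and the lattice approximation. Section \ref{sec3} contains the consequences of total positivity. We solve the lattice system in Section \ref{sec4} and prove the main results in Section \ref{sec5}. The appendix states the classical facts that we use and gives two technical proofs.

\section{Stochastic heat equation, Doss--Sussmann technique}\label{sec2}

Our only standing assumption is the following.

\medskip
($\mathbf H_\xi$) $L,\beta>0$, and $\xi$ is a real space-time white noise on $\R_+\times\T$, defined on $(\Omega,\mathcal F,\bP)$.
\medskip

We embed \eqref{SHE} in the family
\begin{equation}\label{twisted}
\partial_tZ=\tfrac12(\partial_x+\theta)^2Z+\beta Z\xi,\qquad\theta\in\C .
\end{equation}
Multiplication by $e^{\theta x}$ turns \eqref{twisted} into \eqref{SHE} with the boundary condition $Z(x+L)=e^{\theta L}Z(x)$. Put
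\[
g^\theta_{s,t}(y,x)=\frac1L\sum_{\kappa\in\frac{2\pi}L\Z}e^{(t-s)(\theta+\ii\kappa)^2/2}e^{\ii\kappa(y-x)} .
\]
The solution operator $\Phi^\theta_{s,t}$ of \eqref{twisted} on $L^2(\T;\C)$ has the kernel
\begin{equation}\label{chaos}
\Phi^\theta_{s,t}(y,x)=\sum_{n\ge0}\beta^n\int_{s<t_1<\dots<t_n<t}\int_{\T^n}g^\theta_{t_n,t}(y,x_n)\cdots g^\theta_{s,t_1}(x_1,x)\prod_{l=1}^n\xi(dt_l,dx_l).
\end{equation}
Write $\HS$ for the space of Hilbert--Schmidt operators and $\|\cdot\|$ for the operator norm. The series converges in $L^r(\Omega;\HS)$ for all $r<\infty$, locally uniformly in $\theta$ (see Appendix \ref{proofs}). Summing its Taylor series in $\theta$ gives a version which is entire, almost surely as an $\HS$-valued function and almost everywhere as a kernel.

Fix $k\ge1$ and let $\cX=\{\bx:0\le x_1<\dots<x_k<L\}$. The kernel
\begin{equation}\label{K}
K^\theta_{s,t}(\by,\bx)=\det\big[e^{\theta(y_a-x_b)}\Phi^\theta_{s,t}(y_a,x_b)\big]_{a,b=1}^k,\qquad K^\theta_t=K^\theta_{0,t},
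\end{equation}
defines an operator on $L^2(\cX)$ which is conjugate to $\wedge^k\Phi^\theta_{s,t}$ by a fixed multiplication operator. The operators $K^\theta_{n-1,n}$ are independent and identically distributed, so Kingman's theorem gives
\begin{equation}\label{Lambda}
\Lambda_k(\theta):=\inf_{n\ge1}\frac1n\E\log\|K_n^\theta\|=\lim_{n\to\infty}\frac1n\log\|K^\theta_n\|\in[-\infty,\infty)\quad\text{a.s.}
\end{equation}
The Lyapunov exponents, in the sense of \cite{Ru2} and counted with multiplicity, are $\lambda_k(\theta)=\Lambda_k(\theta)-\Lambda_{k-1}(\theta)$, where $\Lambda_0=0$.

From \eqref{chaos} we read off
\begin{equation}\label{sym}
K^{\theta+2\pi\ii/L}_t=K^\theta_t,\qquad K_t^{\bar\theta}=\overline{K_t^\theta}.
\end{equation}
For $a\in\R$ we have $g^{\theta+a}_{s,t}(y,x)=e^{(t-s)(a\theta+a^2/2)}g^\theta_{s,t}(y+at,x+as)$. The shear $(t,x)\mapsto(t,x+at)$ preserves the law of $\xi$, which yields the Galilean invariance
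\begin{equation}\label{galilei}
\Phi^{\theta+a}_{0,t}(\cdot,\cdot)\overset{\rm law}=e^{t(a\theta+a^2/2)}\,\Phi^\theta_{0,t}(\cdot+at,\cdot).
\end{equation}

Now let $N\ge4k$. Let $B_1,\dots,B_N$ be independent standard Brownian motions, extended by $B_{j+N}=B_j$. For $q>0$ consider the Stratonovich system
\begin{equation}\label{OY}
dz_j=q\,z_{j-1}\,dt+z_j\circ dB_j,\qquad j\in\Z .
\end{equation}
The Doss--Sussmann transformation \cite{Doss,Sus} $z_j=e^{B_j}\tilde z_j$ reduces it to
\begin{equation}\label{ODE}
\dot{\tilde z}_j=q\,e^{B_{j-1}-B_j}\tilde z_{j-1}.
\end{equation}
We denote the fundamental matrix of \eqref{OY} by $G_{s,t}(i,j)$, $i,j\in\Z$. It is lower triangular, it satisfies $G(i+N,j+N)=G(i,j)$, and it decays factorially in $i-j$.

We restrict \eqref{OY} to the $N$-dimensional space
\[
V=\{z\in\R^\Z:z_{j+N}=(-1)^{k-1}z_j\}.
\]
For $z^1,\dots,z^k\in V$ and $i_1<\dots<i_k<i_1+N$, the Pl\"ucker coordinate $p_I=\det[z^b_{i_a}]$ depends only on the subset $I=\{i_1,\dots,i_k\}$ of $\Z_N=\Z/N\Z$. Indeed, the sign in the definition of $V$ is that of a cyclic permutation of $k$ rows. Write $J\to I$ if $J$ is obtained from $I$ by replacing some $i\in I$ by $i-1\notin I$. This directed graph is strongly connected. Along solutions of \eqref{OY},
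\begin{equation}\label{plucker}
dp_I=q\sum_{J\to I}p_J\,dt+p_I\circ dB_I,\qquad B_I=\sum_{i\in I}B_i .
\end{equation}
The fundamental matrix of \eqref{plucker} is
\begin{equation}\label{compound}
\bG_{s,t}(I,J)=\det\Big[\sum_{n\in\Z}(-1)^{(k-1)n}G_{s,t}(i_a+nN,j_b)\Big]_{a,b=1}^k .
\end{equation}
We write $\gamma_{k,N}(q)=\lim_{t\to\infty}t^{-1}\E\log\|\bG_{0,t}\|$ for the sum of the first $k$ exponents of \eqref{OY} on $V$.

\begin{proposition}\label{convex}
For $t>0$ all entries of $\bG_{0,t}$ are positive, and their logarithms are continuous convex functions of $B\in C([0,t];\R^N)$.
\end{proposition}

\begin{proof}
The variables $\tilde p_I=e^{-B_I}p_I$ solve $\dot{\tilde p}_I=q\sum_{J\to I}e^{B_J-B_I}\tilde p_J$. The Picard series writes each entry as a sum, over paths in the graph, of integrals of exponentials of linear functionals of $B$. It converges uniformly on bounded sets. Positivity follows from strong connectivity, and log-convexity from H\"older's inequality.
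\end{proof}

To approximate \eqref{twisted}, put
\[
\eps=\frac LN,\qquad q=\frac1{\beta^2\eps},\qquad c=\frac{\beta^2}\eps,\qquad j_t(x)=\Big\lfloor\frac x\eps+\frac t{\eps^2}\Big\rfloor,
\]
and take $B_j(ct)=\beta\eps^{-1}\int_0^t\int_\T\mathbf 1\{j_s(x)\equiv j\bmod N\}\,\xi(ds,dx)$. Define
\begin{equation}\label{PhiN}
\Phi^{N,\theta}_{s,t}(y,x)=\eps^{-1}e^{-c(q+\frac12)(t-s)}\sum_{n\in\Z}e^{-\theta(y+nL-x)}\,G_{cs,ct}\big(j_t(y)+nN,\,j_s(x)\big),
\end{equation}
and define $K^{N,\theta}$ from $\Phi^{N,\theta}$ as in \eqref{K}. The next result is a periodic version of the intermediate disorder limit \cite{AKQ,Nica}; see also \cite{CGS}. We prove the form that we need in Appendix \ref{proofs}.

\begin{proposition}\label{approx}
For $s<t$ and $r<\infty$, we have $\Phi^{N,\theta}_{s,t}\to\Phi^\theta_{s,t}$ and $K^{N,\theta}_{s,t}\to K^\theta_{s,t}$ in $L^r(\Omega;\HS)$ as $N\to\infty$, locally uniformly in $\theta$.
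\end{proposition}

The space $V$ corresponds to the parameter
\[
\theta_k=\ii\pi(k-1)/L .
\]
Given $\bx,\by\in\cX$, let $I=\{j_t(y_a)\}$ and $J=\{j_0(x_b)\}$, as subsets of $\Z_N$. By \eqref{compound},
\begin{equation}\label{KG}
K_t^{N,\theta_k}(\by,\bx)=\eps^{-k}e^{-kc(q+\frac12)t}\,\bG_{0,ct}(I,J)
\end{equation}
if both sets have $k$ elements, and the kernel vanishes otherwise. Each $k$-subset corresponds to a subset of $\cX$ of measure $\eps^k$. Hence $\|K^{N,\theta_k}_t\|=e^{-kc(q+\frac12)t}\|\bG_{0,ct}\|$, and
\begin{equation}\label{LambdaN}
\Lambda_k^N:=\inf_{n\ge1}\frac1n\E\log\|K_n^{N,\theta_k}\|=\frac{\beta^2N}L\Big(\gamma_{k,N}(q)-kq-\frac k2\Big).
\end{equation}

\section{Total positivity analysis}\label{sec3}

\subsection{Minors for the lattice system}

The first lemma is of a type known for dimer models \cite{KOS} and for totally nonnegative loops \cite{LP}. We include a direct proof.

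\begin{lemma}\label{zeros}
Let $t>0$, $i_1<\dots<i_k<i_1+N$ and $j_1<\dots<j_k<j_1+N$. Every zero $\zeta\ne0$ of
\[
\Delta(\zeta)=\det\Big[\sum_{n\in\Z}\zeta^nG_{0,t}(i_a+nN,j_b)\Big]_{a,b=1}^k
\]
satisfies $(-1)^k\zeta>0$.
\end{lemma}

\begin{proof}
Extend the indices by $i_{a+k}=i_a+N$ and $j_{a+k}=j_a+N$. Adding a multiple of $N$ to all $i_a$ multiplies $\Delta$ by a power of $\zeta$, so we may assume $i_a\ge j_a$ for all $a$.

The Euler scheme with $m$ steps for \eqref{ODE} approximates $G_{0,t}$ by a matrix $G^m$. It is the product of a positive diagonal matrix and $m$ lower bidiagonal matrices with positive entries on both diagonals, all of them $N$-periodic. For fixed $\zeta$, the sums in $\Delta$ solve an $N$-dimensional linear equation, so the corresponding determinants $\Delta^m$ converge to $\Delta$ locally uniformly on $\C\setminus\{0\}$. Moreover $\Delta((-1)^{k-1})>0$ by Proposition \ref{convex}. By Hurwitz's theorem it suffices to prove the claim for $\Delta^m$ with $m\ge\max_a(i_a-j_a)$.

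The matrix $A(a,b)=G^m(i_a,j_b)$, $a,b\in\Z$, is banded and totally nonnegative. Its section $A_M$ on $[-M,M]$ is invertible. To see this, expand $\det A_M$ by the Cauchy--Binet formula. All terms are nonnegative, and the disjoint paths $l\mapsto\min(j_a+l,i_a)$ give a positive one.

Suppose $\Delta^m(\zeta)=0$. Then $Av=0$ for some sequence $v\neq0$ with $v_{b-k}=\zeta v_b$, and we normalize $v_{b_0}=1$ for some $b_0$. Let $r$ be the restriction of $\re v$ to $[-M,M]$. Since $A$ is banded, the number of nonzero entries of $A_Mr$ is bounded independently of $M$. With $\Sigma=\operatorname{diag}((-1)^a)$ we have
\[
\Sigma r=(\Sigma A_M^{-1}\Sigma)\,\Sigma A_Mr .
\]
By (F2) in Appendix \ref{facts}, the number of sign changes of $\Sigma r$ is bounded independently of $M$. The entries of $\Sigma r$ at the positions $b_0-nk$ are $(-1)^{b_0}\re[((-1)^k\zeta)^n]$. This sequence changes sign infinitely often unless $(-1)^k\zeta>0$.
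\end{proof}

The second lemma converts bounds in probability for the logarithm of a minor into bounds in expectation. This use of Ehrhard's inequality follows Paouris and Valettas \cite{PV}.

\begin{lemma}\label{ehrhard}
Let $F$ be a continuous convex function of $B\in C([0,t];\R^N)$, and let $\alpha\in\R$, $h>0$, $\delta\in(0,1)$. If
\[
\bP(F\le\alpha)\le1-\delta,\qquad\bP(F\le\alpha+h)\ge1-\delta/2,
\]
then $\E(\alpha-F)_+\le C_\delta h$, where $C_\delta$ depends only on $\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the standard normal distribution function, $a=\mathcal N^{-1}(1-\delta)$ and $b=\mathcal N^{-1}(1-\delta/2)$. By (F3), the function $s\mapsto\mathcal N^{-1}(\bP(F\le s))$ is concave. Hence $\bP(F\le\alpha-rh)\le\mathcal N(a-r(b-a))$ for $r\ge0$. Integrate over $r$.
\end{proof}

\subsection{Minors for the stochastic heat equation}

Let $\bQ$ be the product of $\bP$ and the normalized Lebesgue measure on $\cX^2$. We regard $K_t^\theta(\by,\bx)$ as a random variable under $\bQ$. Put
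\[
\mathcal S=\{w\in\C:|\im w|<\pi/L\}.
\]

\begin{proposition}\label{contpos}
Let $t>0$. Then $\bQ$-almost surely, $K_t^{\theta_k}(\by,\bx)>0$ and $w\mapsto K_t^{\theta_k+w}(\by,\bx)$ has no zeros in $\mathcal S$.
\end{proposition}

\begin{proof}
By Proposition \ref{approx} and Cauchy's formula, there is a subsequence of $N$ along which, $\bQ$-almost surely, $K_t^{N,\theta}(\by,\bx)\to K_t^\theta(\by,\bx)$ locally uniformly in $\theta$. In particular $K_t^{\theta_k}\ge0$, by \eqref{KG}.

The It\^o form of \eqref{plucker} shows that $e^{-kt/2}\E\bG_{0,t}$ is the fundamental matrix of \eqref{plucker} without noise. It is therefore given by \eqref{compound} with $G$ replaced by $e^{-t/2}\E G$. Passing to the limit,
\[
\E K^{\theta_k}_t(\by,\bx)=\det\big[e^{\theta_k(y_a-x_b)}g_{0,t}^{\theta_k}(y_a,x_b)\big].
\]
The right side is real analytic. It is not identically zero, because the heat semigroup is injective. Thus $\bP(K_t^{\theta_k}(\by,\bx)>0)>0$ for almost every $(\by,\bx)$.

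For almost every such point, the functions $F=\log K_t^{N,\theta_k}(\by,\bx)$ satisfy the hypotheses of Lemma \ref{ehrhard} for large $N$ in the subsequence, with $\alpha,h,\delta$ independent of $N$. Fatou's lemma gives $\E(\alpha-\log K^{\theta_k}_t(\by,\bx))_+<\infty$, which proves positivity.

Finally, apply Lemma \ref{zeros} with $\zeta=e^{-(\theta_k+w)L}=(-1)^{k-1}e^{-wL}$. It shows that $K_t^{N,\theta_k+w}(\by,\bx)$ has no zeros in $\mathcal S$ for large $N$. The limit is nonzero at $w=0$, so Hurwitz's theorem completes the proof.
\end{proof}

\section{Lyapunov exponents of the lattice system}\label{sec4}

In this section $q>0$ is arbitrary. Let $\Gr$ be the Grassmannian of $k$-planes in $V\cong\R^N$, with its rotation invariant probability measure $\mathrm{vol}$. Let $\Gr_+$ be the open set of planes which have a basis with all $p_I>0$. System \eqref{OY} induces a diffusion on $\Gr$ with generator
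\[
\cL=\frac12\sum_{i\in\Z_N}T_i^2+qX,\qquad T_ip_I=\mathbf 1_{i\in I}\,p_I,\qquad Xp_I=\sum_{J\to I}p_J .
\]
The vector field $T_i$ is induced by the projection on the $i$-th coordinate. The vector field $X$ is induced by the shift $(Sz)_j=z_{j-1}$.

Let $I_j=\{j+1,\dots,j+k\}$. On $\Gr_+$ define
\begin{equation}\label{W}
W_j=\frac{Xp_{I_j}}{p_{I_j}}=\frac{p_{\{j,\,j+2,\dots,j+k\}}}{p_{I_j}},\qquad W=\sum_{j\in\Z_N}W_j,\qquad dm=\frac{|p|^N}{\prod_{j\in\Z_N}p_{I_j}}\,d\mathrm{vol},
\end{equation}
where $|p|$ is the Euclidean norm of $(p_I)$. Write $\langle f\rangle=\int_{\Gr_+}fe^{-qW}dm$.

\begin{lemma}\label{proper}
There is $C=C(k,N)$ such that $p_J/p_I\le(1+W)^C$ on $\Gr_+$ for all $I,J$.
\end{lemma}

\begin{proof}
By strong connectivity, it suffices to show that $p_{R\cup\{i\}}/p_{R\cup\{i+1\}}\le W_i$ for every $(k-1)$-subset $R$ of $\{i+2,\dots,i+N-1\}$. Apply the Pl\"ucker relation (F1) with $a=i$ and $b=i+1$, and drop the first term on its right side. This shows that the ratio increases when an element of $R$ is replaced by a smaller one. It is therefore largest for $R=\{i+2,\dots,i+k\}$, where it equals $W_i$.
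\end{proof}

By Lemma \ref{proper}, $W\to\infty$ at the boundary of $\Gr_+$, and all ratios $|p|/p_I$ are bounded by powers of $1+W$. So the density of $e^{-qW}m$, extended by zero, is a smooth function on the compact manifold $\Gr$. The same holds after multiplication by any polynomial in the ratios $p_J/p_I$. This justifies all integrations by parts below.

\begin{proposition}\label{invariant}
The measure $e^{-qW}m$ is invariant for $\cL$, and
\begin{equation}\label{FK}
\gamma_{k,N}(q)=D\log\langle1\rangle,\qquad\text{where } D=-\frac qN\frac d{dq}.
\end{equation}
\end{proposition}

\begin{proof}
The tangent space of $\Gr$ at a plane $E$ is $\operatorname{Hom}(E,V/E)$. Hence $A\in GL(V)$ has Jacobian $|\det A|^k|p|^N/|(\wedge^kA)p|^N$ with respect to $\mathrm{vol}$. The vector field induced by a matrix $Y$ therefore has divergence $k\operatorname{tr}Y-\sum_jY\log p_{I_j}$ with respect to $m$. In particular
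\begin{equation}\label{div}
\operatorname{div}_mT_i=0,\qquad\operatorname{div}_mX=-W .
\end{equation}
From \eqref{W},
\begin{equation}\label{TW}
T_iW=W_i-W_{i-1},\qquad\sum_iT_i^2W=2W .
\end{equation}
Next, $X^2p_{I_j}=(U_j+U_j')p_{I_j}$, where
\[
U_j=\frac{p_{\{j-1,\,j+2,\dots,j+k\}}}{p_{I_j}},\qquad U'_j=\frac{p_{\{j,\,j+1,\,j+3,\dots,j+k\}}}{p_{I_j}},
\]
and $U_j'=0$ if $k=1$. We have $W_{j-1}W_j=U'_{j-1}+U_j$. This is immediate for $k=1$. For $k\ge2$ it is (F1) with $(a,b,c,d)=(j-1,j,j+1,j+k)$ and $R=\{j+2,\dots,j+k-1\}$. Consequently
\begin{equation}\label{XW}
XW=\sum_j(U_j+U'_j-W_j^2)=-\frac12\sum_j(W_j-W_{j-1})^2 .
\end{equation}
By \eqref{div}, the adjoint of $\cL$ with respect to $m$ is $\cL^*=\frac12\sum_iT_i^2-qX+qW$. By \eqref{TW} and \eqref{XW},
\[
e^{qW}\cL^*e^{-qW}=-qW+\frac{q^2}2\sum_i(W_i-W_{i-1})^2+q^2XW+qW=0 .
\]
Since the diffusion semigroup preserves $C^\infty(\Gr)$, invariance follows.

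Start \eqref{plucker} from a plane with law $e^{-qW}m/\langle1\rangle$, independent of $B$. By \eqref{plucker},
\[
d\,\frac1N\sum_j\log p_{I_j}=\frac qNW\,dt+\frac kN\sum_idB_i .
\]
The difference $\log|p|-\frac1N\sum_j\log p_{I_j}$ is a function of the plane, and it is integrable by Lemma \ref{proper}. By stationarity,
\[
\E\log\frac{|p(t)|}{|p(0)|}=t\,\frac qN\frac{\langle W\rangle}{\langle1\rangle}=t\,D\log\langle1\rangle .
\]
Since $\bG_{0,t}$ has positive entries, $\|\bG_{0,t}\|\min_Ip_I(0)\le|p(t)|\le\|\bG_{0,t}\|\,|p(0)|$. Using Lemma \ref{proper} again and letting $t\to\infty$, we obtain \eqref{FK}.
\end{proof}

To evaluate $\langle1\rangle$, put
\[
\cM(\zeta)=\frac1{2\pi\ii}\int_{\re s=1}\Gamma(s)^N\zeta^{-Ns}\,ds\quad\Big(|\arg\zeta|<\frac\pi2\Big),\qquad\omega_a=e^{\ii\pi(2a-k-1)/N}\quad(1\le a\le k),
\]
and define the Wronskian
\[
\t_{k,N}(q)=\det\big[D^r\cM(q\omega_a)\big]_{0\le r\le k-1,\ 1\le a\le k}.
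\]
The following consequence of Stirling's formula is proved in Appendix \ref{proofs}.

\begin{lemma}\label{stirling}
(i) For fixed $N,r,a$ there is $C$ such that $|D^r\cM(q\omega_a)|\le Cq^Ce^{-Nq\re\omega_a}$ for $q\ge1$.

(ii) Let $q=bN$. There is a constant $c_k\ne0$ such that
\[
\lim_{N\to\infty}\Big(\frac q{2\pi}\Big)^{kN/2}e^{kNq}\,\tau_{k,N}(q)=c_k\,b^{k^2/2}\exp\Big(\frac{\pi^2k(k^2-1)}6\,b-\frac k{24b}\Big),
\]
locally uniformly in the sector $b\neq0$, $|\arg b|<\pi/8$.
\end{lemma}

\begin{theorem}\label{lattice}
For $N\ge4k$ and $q>0$ we have $\gamma_{k,N}(q)=D\log\tau_{k,N}(q)$.
\end{theorem}

\begin{proof}
Let $f_I=p_I/p_{I_0}$ and $v_I(q)=\langle f_I\rangle$, so that $v_{I_0}=\langle1\rangle$. We derive a linear differential equation for $v$ and then identify its solution.

\emph{Step 1.} Fix $I$ and put $n_i=\mathbf 1_{i\in I}-\mathbf 1_{i\in I_0}$ for $1\le i\le N$. Then $T_if_I=n_if_I$. Integration by parts along $T_i$ gives
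\[
n_iv_I=q\langle(W_i-W_{i-1})f_I\rangle .
\]
Summing over $1\le i\le j$, then over $1\le j\le N$, and using $\sum_in_i=0$, we get
\[
q\langle Wf_I\rangle=Nq\langle W_0f_I\rangle-\Big(\sum_{i=1}^Ni\,n_i\Big)v_I .
\]
On the other hand $Xf_I=\sum_{J\to I}f_J-W_0f_I$, so the identity $\langle\cL f_I\rangle=0$ reads
\[
q\langle W_0f_I\rangle=|I\setminus I_0|\,v_I+q\sum_{J\to I}v_J .
\]
Since $Dv_I=\frac qN\langle Wf_I\rangle$, we conclude that
\begin{equation}\label{connection}
Dv_I=q\sum_{J\to I}v_J+\frac1N\Big(\sum_{i\in I}(k-i)-\frac{k(k-1)}2\Big)v_I,
\end{equation}
where the elements of $I$ are now represented in $\{k-N+1,\dots,k\}$.

\emph{Step 2.} Under the integral defining $\cM(q\omega_a)$, the operator $D$ acts as multiplication by $s$. Using $s\Gamma(s)=\Gamma(s+1)$ and $\omega_a^N=(-1)^{k-1}$, and shifting the contour, we find
\[
D^N\cM(q\omega_a)=(-1)^{k-1}q^N\cM(q\omega_a).
\]
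Define $y^a(q)\in V\otimes\C$ by $y^a_{k-r}=q^{-r}D^r\cM(q\omega_a)$ for $0\le r<N$. Then
\[
Dy^a_i=q\,y^a_{i-1}+\frac{k-i}N\,y^a_i,\qquad k-N<i\le k .
\]
Let $\tilde v$ be $q^{k(k-1)/2}$ times the Pl\"ucker vector of $y^1,\dots,y^k$. It follows that $\tilde v$ solves \eqref{connection} and that $\tilde v_{I_0}=\pm\tau_{k,N}$.

The functions $\cM(q\omega_a)$ are the inverse Mellin transforms, in the variable $q^N$, of the linearly independent functions $\Gamma(s)^Ne^{-\ii\pi(2a-k-1)s}$. So the $y^a$ are independent solutions of a linear system, and $\tilde v\ne0$.

\emph{Step 3.} Equation \eqref{connection} has the form $v'=-(N\bS+O(1/q))v$, where $\bS$ is the adjacency matrix of our graph. This matrix is the derivation of $\wedge^kV$ induced by the orthogonal map $S$. It is therefore normal, and its eigenvalues are the sums of $k$ distinct $N$-th roots of $(-1)^{k-1}$. Its Perron eigenvalue is $\sigma=\sum_a\omega_a$. This eigenvalue is simple, and all others have real part at most some $\sigma'<\sigma$.

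Pairing the positive vector $v$ with the positive left eigenvector of $\bS$ gives $q^{-1}\log|v|\to-N\sigma$ as $q\to\infty$. Lemma \ref{stirling}(i) gives $\limsup q^{-1}\log|\tilde v|\le-N\sigma$. If $v$ and $\tilde v$ were independent, normality would give
\[
\frac d{dq}\log|v\wedge\tilde v|\ge-N(\sigma+\sigma')-O(1/q),
\]
contradicting these two estimates. Hence $\tau_{k,N}$ is a nonzero constant multiple of $\langle1\rangle$, and \eqref{FK} proves the theorem.
\end{proof}

\begin{corollary}\label{limitN}
As $N\to\infty$,
\[
\Lambda_k^N\longrightarrow\Lambda_k^*:=-\frac{\pi^2k(k^2-1)}{6L^2}-\frac{\beta^2k^2}{2L}-\frac{\beta^4k}{24}.
\]
\end{corollary}

\begin{proof}
The functions in Lemma \ref{stirling}(ii) are holomorphic in $b$ and their limit has no zeros. We may therefore apply $-b\,\partial_b\log$ to both sides. Since $-b\,\partial_b=ND$, Theorem \ref{lattice} gives
\[
N\Big(\gamma_{k,N}(q)-kq-\frac k2\Big)\to-\frac{\pi^2k(k^2-1)}6\,b-\frac{k^2}2-\frac k{24b}.
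\]
Take $b=1/(\beta^2L)$ and use \eqref{LambdaN}.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The pair $(W,m)$ consists of the superpotential and the volume form of \cite{MR}. Equation \eqref{connection} is the quantum connection of the Grassmannian, which Marsh and Rietsch established for integrals of this kind by other means. Its description as an exterior power is also known, see \cite{GGI}. Our contribution in this section is the invariance of $e^{-qW}m$ under \eqref{OY} and the resulting formula for the exponents.
\item O'Connell \cite{OC} found a related connection between system \eqref{OY} without periodicity and the quantum Toda lattice. For $k=1$, the measure in Proposition \ref{invariant} is the known stationary law of the periodic system, see \cite{CGS}.
\end{enumerate}
\end{remark}

\section{Lyapunov exponents of the stochastic heat equation}\label{sec5}

By Proposition \ref{approx}, the variables $\log^+\|K_n^{N,\theta_k}\|$ are uniformly integrable for fixed $n$. Fatou's lemma gives $\limsup_N\E\log\|K_n^{N,\theta_k}\|\le\E\log\|K_n^{\theta_k}\|$. With \eqref{Lambda}, \eqref{LambdaN} and Corollary \ref{limitN}, this yields
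\begin{equation}\label{usc}
\Lambda_k(\theta_k)\ge\Lambda_k^*>-\infty .
\end{equation}
For the reverse inequality, and for other values of $\theta$, we compare the norm of $K_n^\theta$ with a typical value of its kernel.

\begin{lemma}\label{typical}
Suppose $\Lambda_k(\theta)>-\infty$. There is a sequence of integers $n\to\infty$ along which, under $\bQ$:

(i) $K_n^\theta(\by,\bx)/\|K_n^\theta\|$ converges in law to a variable which is not almost surely zero;

(ii) $n^{-1}\log K_n^{\theta_k}(\by,\bx)\to\Lambda_k(\theta_k)$ in probability.
\end{lemma}

\begin{proof}
Let $K$ stand for either $K^\theta$ or $K^{\theta_k}$, and put $a_n=\E\log\|K_n\|$. In both cases $a_n/n$ has a finite limit and $a_n-a_{n-2}\le a_2$. By considering the sum of the two sequences, we find a constant $C$ and infinitely many $n$ such that $a_m-a_{m-2}\ge-C$ for both sequences and for both $m\in\{n-2,n\}$.

For these $m$, the nonnegative variables
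\[
\log\frac{\|K_{m-1,m}\|\,\|K_{1,m-1}\|\,\|K_{0,1}\|}{\|K_m\|}
\]
have bounded means. Hence the ratios $\|K_{1,m-1}\|/\|K_m\|$ are tight. The operators $K_{m-1,m}$ and $K_{0,1}$ have a fixed law on $\HS$. If $A,A'$ range over a compact subset of $\HS$ and $Y$ over a norm bounded set of operators, then the products $AYA'$ form a relatively compact subset of $\HS$, as one sees by finite rank approximation. Therefore the operators $K_m/\|K_m\|$ are tight in $\HS$.

Pass to a subsequence along which they converge in law, for both choices of $K$ and of $m$. The limits have operator norm one, which proves (i).

For $K=K^{\theta_k}$, the operators
\[
\frac{K_n}{\|K_{1,n-1}\|}=K_{n-1,n}\,\frac{K_{1,n-1}}{\|K_{1,n-1}\|}\,K_{0,1}
\]
converge in law in $\HS$ to a product $K'MK''$. Here $M$ is a nonzero nonnegative kernel, and $K',K''$ are positive almost everywhere by Proposition \ref{contpos}. The kernel of the product is thus positive and finite almost everywhere. So $\log K_n(\by,\bx)-\log\|K_{1,n-1}\|$ is tight under $\bQ$, and (ii) follows from \eqref{Lambda}.
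\end{proof}

\begin{proposition}\label{center}
$\Lambda_k(\theta_k)=\Lambda_k^*$.
\end{proposition}

\begin{proof}
Write $\Lambda=\Lambda_k(\theta_k)$ and fix $\eta>0$. By Lemma \ref{typical}(ii) and Proposition \ref{approx}, there are arbitrarily large $n$ such that the event
\[
\big|n^{-1}\log K_n^{N,\theta_k}(\by,\bx)-\Lambda\big|<\eta
\]
has $\bQ$-probability at least $0.99$ for all large $N$. Fix such $n$ and $N$, and put $A=e^{-kc(q+\frac12)n}\bG_{0,cn}$.

By \eqref{KG} and Markov's inequality, a proportion at least $0.96$ of all pairs $(I,J)$ satisfy
\[
\bP\big(|\log(\eps^{-k}A(I,J))-n\Lambda|<n\eta\big)\ge3/4 .
\]
Call these pairs good. For a good pair, Proposition \ref{convex} and Lemma \ref{ehrhard} with $\delta=1/2$ give
\[
\bar A(I,J):=\exp\E\log A(I,J)\ge\eps^ke^{n(\Lambda-C\eta)},
\]
with an absolute constant $C$. The pairs such that both $(I,J)$ and $(J,I)$ are good form a symmetric set containing at least half of all pairs. Testing on the constant vector shows that the indicator matrix of this set has spectral radius at least $\frac12\binom Nk$. Thus the spectral radius of $\bar A$ is at least $\frac12\binom Nk\eps^ke^{n(\Lambda-C\eta)}$.

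On positive random variables the functional $\exp\E\log$ is multiplicative, and it is superadditive by Jensen's inequality. Hence the product of $l$ independent copies of $A$ satisfies
\[
\exp\E\log(A_l\cdots A_1)(I,J)\ge\bar A^l(I,J).
\]
Letting $l\to\infty$, we obtain
\[
\Lambda_k^N\ge\Lambda-C\eta+\frac1n\log\Big(\frac12\binom Nk\eps^k\Big).
\]
Since $\binom Nk\eps^k\to L^k/k!$, we may let $N\to\infty$, then $n\to\infty$, then $\eta\to0$. This gives $\Lambda_k^*\ge\Lambda$, and \eqref{usc} finishes the proof.
\end{proof}

Let $\lambda_1^0(\theta)\ge\lambda^0_2(\theta)\ge\dots$ be the numbers $\frac12\re(\theta+\ii\kappa)^2$, $\kappa\in\frac{2\pi}L\Z$. They are the exponents of \eqref{twisted} without noise.

\begin{theorem}\label{main}
Assume ($\mathbf H_\xi$). For all $\theta\in\C$ and $k\ge1$,
\[
\lambda_k(\theta)=\lambda_k^0(\theta)-\frac{(2k-1)\beta^2}{2L}-\frac{\beta^4}{24}.
\]
\end{theorem}

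\begin{proof}
We first show that
\begin{equation}\label{strip}
\Lambda_k(\theta_k+w)=h(w):=\Lambda_k^*+\frac k2\re(w^2),\qquad w\in\mathcal S .
\end{equation}

\emph{Step 1.} Take any sequence of $n$ along which Lemma \ref{typical}(ii) holds, and put
\[
h_n(w)=\frac1n\log|K_n^{\theta_k+w}(\by,\bx)| .
\]
By Proposition \ref{contpos}, $h_n$ is $\bQ$-almost surely harmonic in $\mathcal S$. By \eqref{sym}, $h_n(\bar w)=h_n(w)$.

Independence and submultiplicativity give $\E\|K_n^\theta\|^2_{\HS}\le C^n$, locally uniformly in $\theta$. By the mean value inequality for holomorphic functions and the Borel--Cantelli lemma, the $h_n$ are $\bQ$-almost surely bounded above on compact sets, uniformly in $n$.

Let $a\in\R$. Up to a factor bounded above and below independently of $n$, the quantity $|K_n^{\theta_k+a}(\by,\bx)|$ equals $|\det[\Phi_{0,n}^{\theta_k+a}(y_i,x_j)]|$. The latter is symmetric in $\by\in\T^k$ and in $\bx\in\T^k$. Lebesgue measure is translation invariant and $\theta_k$ is imaginary, so \eqref{galilei} and Proposition \ref{center} give
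\[
h_n(a)\to\Lambda_k^*+ka^2/2=h(a)\quad\text{in $\bQ$-probability}.
\]
Along a further subsequence this holds almost surely for all rational $a$.

By Harnack's inequality the $h_n$ then form a normal family. Every limit is harmonic, equals $h$ on $\R$, and has zero normal derivative on $\R$ by symmetry. It therefore equals $h$. We have shown that $h_n\to h$ on $\mathcal S$, $\bQ$-almost surely along a subsequence.

\emph{Step 2.} Fix $w\in\mathcal S$ and let $\theta=\theta_k+w$. The ratios $|K_n^\theta(\by,\bx)|/\|K^\theta_n\|_{\HS}$ are tight under $\bQ$, and $\|K_n^\theta\|_{\HS}\le\|K^\theta_{1,n}\|\,\|K^\theta_{1}\|_{\HS}$. So Step 1 gives $\Lambda_k(\theta)\ge h(w)>-\infty$.

We may now apply Lemma \ref{typical} to this $\theta$, and repeat Step 1 along the sequence which it provides. By part (i) of that lemma, there is $\delta>0$ such that $|K_n^\theta(\by,\bx)|\ge\delta\|K_n^\theta\|$ with $\bQ$-probability at least $\delta$ for large $n$. Hence $\Lambda_k(\theta)\le h(w)$, and \eqref{strip} is proved.

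\emph{Step 3.} The function $\Lambda_k$ is subharmonic on $\C$, being the decreasing limit of the subharmonic functions $2^{-j}\E\log\|K^\theta_{2^j}\|$. It is also $2\pi\ii/L$-periodic. The function $h$ takes the same values on the two edges of $\mathcal S$, so its periodic extension is continuous. This extension agrees with $\Lambda_k(\theta_k+\cdot)$ almost everywhere. A subharmonic function is the limit of its averages over small discs, so \eqref{strip} holds on the closed strip.

The eigenvalues of $\frac12(\partial_x+\theta_k+w)^2$ are $\frac12(w+\ii\pi l/L)^2$ with $l\equiv k-1\pmod 2$. For $|\im w|\le\pi/L$, the $k$ largest real parts are attained for $|l|\le k-1$. These $l$ have sum $0$ and sum of squares $k(k^2-1)/3$. Thus \eqref{strip} and periodicity give
\[
\Lambda_k(\theta)=\sum_{j=1}^k\lambda_j^0(\theta)-\frac{\beta^2k^2}{2L}-\frac{\beta^4k}{24},\qquad\theta\in\C .
\]
Subtracting the same formula for $k-1$ proves the theorem.
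\end{proof}

By Proposition \ref{convex} and its proof, $\bG$ is the partition function of $k$ non-intersecting paths on the ring. Its limit $K^{\theta_k}$ is the Karlin--McGregor determinant which defines the partition function of $k$ non-intersecting continuum polymers on the cylinder, as in \cite{OW} for the line. Its growth rate is $\Lambda_k^*$, and we obtain the following.

\begin{corollary}\label{polymer}
If $L\to\infty$ and $k/L\to\rho$, then
\[
\frac1L\lim_{n\to\infty}\frac1n\log\|K_n^{\theta_k}\|\longrightarrow-\frac{\pi^2}6\rho^3-\frac{\beta^2}2\rho^2-\frac{\beta^4}{24}\rho .
\]
\end{corollary}

The cubic and quadratic terms are those predicted in \cite{EK}. The linear term is the free energy of single polymers in the It\^o normalization.

\subsection*{Special case: the Burgers equation}

Let $\theta=0$ and write $\Phi_n=\Phi^0_{0,n}$. We use two standard facts, see \cite{FQ,GK,Ros}. The kernel of $\Phi_n$ is continuous and strictly positive. If $\log Z_0$ is $\beta$ times a Brownian bridge independent of $\xi$, then $Z_n=\Phi_nZ_0$ is such that $\log Z_n-\log Z_n(0)$ has that same law for all $n$. This defines the stationary solution $u=\partial_x\log Z$ of \eqref{SBE}.

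The derivative of the map $H\mapsto\log\Phi_ne^H$ at $H=\log Z_0$ is
\[
J_nf=\frac{\Phi_n(Z_0f)}{Z_n},\qquad J_n1=1 .
\]
Let $\Pi$ be the orthogonal projection of $L^2(\T)$ onto the functions of mean zero. The linearization of \eqref{SBE} sends $\partial_xf$ to $\partial_xJ_nf$. In the $H^{-1}$ norm it is therefore represented by $\bar J_n=\Pi J_n=\Pi J_n\Pi$. Its exponents are defined by
\[
\chi_1+\dots+\chi_k=\lim_{n\to\infty}\frac1n\log\|\wedge^k\bar J_n\| .
\]

\begin{theorem}\label{burgers}
Assume ($\mathbf H_\xi$). These limits exist almost surely, and
\[
\chi_k=\lambda_{k+1}(0)-\lambda_1(0)=-\frac{2\pi^2}{L^2}\Big\lceil\frac k2\Big\rceil^2-\frac{k\beta^2}L .
\]
Moreover, the large volume limit \eqref{density} holds.
\end{theorem}

\begin{proof}
By stationarity and the Borel--Cantelli lemma, the oscillation of $\log Z_n$ on $\T$ is $o(n)$. By positivity of the kernels,
\[
\frac{\|Z_n\|_{L^2}}{\|Z_0\|_{L^2}}\le\|\Phi_n\|\le\frac{\|\Phi_1\|_{L^2\to L^\infty}}{\min Z_1}\,\|Z_n\|_{L^2}.
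\]
Hence $n^{-1}\log Z_n\to\lambda_1(0)$ uniformly on $\T$, and
\[
\frac1n\log\|\wedge^kJ_n\|\to\Lambda_k(0)-k\lambda_1(0),\qquad k\ge1 .
\]
We claim that
\[
\|\wedge^{k+1}J_n\|/\|J_n\|\le\|\wedge^k\bar J_n\|\le\|\wedge^{k+1}J_n\| .
\]
For the first inequality, note that $J_n-\bar J_n$ has rank one, so the singular values satisfy $s_j(\bar J_n)\ge s_{j+1}(J_n)$. For the second, apply $\wedge^{k+1}J_n$ to $1\wedge f_1\wedge\dots\wedge f_k$, where the $f_j$ have mean zero. Since $n^{-1}\log\|J_n\|\to0$, we get $\chi_k=\lambda_{k+1}(0)-\lambda_1(0)$. Theorem \ref{main} gives the stated value.

If $k/L\to\rho$, then $\chi_k\to-\frac12\pi^2\rho^2-\beta^2\rho$. Solving $\frac12\pi^2\rho^2+\beta^2\rho=s$ for $\rho\ge0$ gives \eqref{density}.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The rate $\chi_1$ also controls synchronization for the nonlinear equation. If $Z'$ is another solution with continuous positive initial value, then $Z_n'/Z_n=J_n(Z'_0/Z_0)$ stays between the minimum and the maximum of $Z_0'/Z_0$. Hence $\|u'_n-u_n\|_{H^{-1}}\le C\|\bar J_n\|$ with a random constant $C$, and
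\[
\limsup_{n\to\infty}\frac1n\log\|u_n'-u_n\|_{H^{-1}}\le-\frac{2\pi^2}{L^2}-\frac{\beta^2}L\quad\text{a.s.}
\]
\item The limiting density of exponents at $-s$ is $(\beta^4+2\pi^2s)^{-1/2}$. The noise thus removes the singularity which the density of the heat equation has at $s=0$.
\item Our argument needs a scalar equation in one space dimension for total positivity, and white noise for Proposition \ref{invariant}. It does not settle Ruelle's problem for the Navier--Stokes equations.
\end{enumerate}
\end{remark}

\section{Appendix}

\subsection{Classical facts}\label{facts}

\noindent(F1) \emph{Pl\"ucker relation.} Let $a<b<c<d<a+N$, and let $R\subset\Z_N$ be a set of $k-2$ elements containing none of $a,b,c,d$. Writing $p_{Rab}=p_{R\cup\{a,b\}}$, we have
\[
p_{Rac}\,p_{Rbd}=p_{Rab}\,p_{Rcd}+p_{Rad}\,p_{Rbc}.
\]

\noindent(F2) \emph{Totally nonnegative matrices} \cite{Pin}. A matrix is totally nonnegative if all its minors are nonnegative. Products of nonnegative bidiagonal matrices have this property. If a finite square matrix $A$ is invertible and totally nonnegative, then so is $\Sigma A^{-1}\Sigma$, where $\Sigma=\operatorname{diag}((-1)^a)$. For such $A$ and any real vector $v$, the vector $Av$ has at most as many sign changes as $v$, zero entries being discarded.

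\medskip
\noindent(F3) \emph{Ehrhard's inequality} \cite{Ehr,Bog}. Let $\mu$ be a Gaussian measure on a separable Banach space, let $A,A'$ be closed convex sets of positive measure, and let $0<t<1$. Then
\[
\mathcal N^{-1}\big(\mu(tA+(1-t)A')\big)\ge t\,\mathcal N^{-1}(\mu(A))+(1-t)\,\mathcal N^{-1}(\mu(A')).
\]

\subsection{Proofs}\label{proofs}

\begin{proof}[\bf Proof of Proposition \ref{approx}]
Since $cq=\eps^{-2}$, the matrix $e^{-c(q+\frac12)(t-s)}G_{cs,ct}$ is the fundamental matrix of the It\^o system
\[
dz_j=\eps^{-2}(z_{j-1}-z_j)\,dt+z_j\,dB_j(ct).
\]
Its deterministic part generates a Poisson process of rate $\eps^{-2}$. Iterating the variation of constants formula and using the definition of $B_j$, we see that $\Phi^{N,\theta}$ is given by the series \eqref{chaos} with $g^\theta$ replaced by $g^{N,\theta}=\E\Phi^{N,\theta}$.

Put $d=\eps(j_t(y)-j_s(x))-(t-s)/\eps$, so that $|d-(y-x)|\le\eps$. Discrete Fourier inversion gives
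\[
g^{N,\theta}_{s,t}(y,x)=\frac{e^{\theta(d-y+x)}}L\sum_{\kappa\in\frac{2\pi}L\Z\cap(-\frac\pi\eps,\frac\pi\eps]}e^{(t-s)\psi_\eps(\theta+\ii\kappa)}e^{\ii\kappa d},\qquad\psi_\eps(v)=\frac{e^{-\eps v}-1+\eps v}{\eps^2}.
\]
We have $\psi_\eps(v)\to v^2/2$ as $\eps\to0$, and for real $a,b$
\[
\re\psi_\eps(a+\ii b)=\psi_\eps(a)-\eps^{-2}e^{-\eps a}(1-\cos\eps b).
\]
Let $\theta$ and $t-s$ range over bounded sets. For large $N$ it follows that $\re\psi_\eps(\theta+\ii\kappa)\le C-\kappa^2/C$ over the range of summation. Thus $g_{s,t}^{N,\theta}\to g_{s,t}^\theta$ uniformly in $x,y,\theta$ for each $s<t$. By Parseval's identity,
\[
\sup_x\int_\T|g_{s,t}^{N,\theta}(y,x)|^2dy\le C(t-s)^{-1/2},
\]
and the same bound holds for $g^\theta$.

By the It\^o isometry, the $n$-th term of either series has squared norm in $L^2(\Omega;\HS)$ at most
\[
C^{n+1}\int_{s=t_0<t_1<\dots<t_{n+1}=t}\ \prod_{l=0}^n(t_{l+1}-t_l)^{-1/2}\,dt_1\cdots dt_n=\frac{(C\sqrt\pi)^{n+1}(t-s)^{(n-1)/2}}{\Gamma(\frac{n+1}2)}.
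\]
Dominated convergence in the same integral shows that each term converges as $N\to\infty$, uniformly in $\theta$. For $r\ge2$, hypercontractivity bounds the $L^r$ norm on the $n$-th Wiener chaos by $(r-1)^{n/2}$ times the $L^2$ norm. The resulting bounds are summable in $n$. This proves the convergence of \eqref{chaos} and the assertion for $\Phi$.

The assertion for $K$ follows by H\"older's inequality, because $A\mapsto\wedge^kA$ is a continuous polynomial map between Hilbert--Schmidt spaces.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{stirling}]
Let $|\zeta|\ge1$ and $|\arg\zeta|\le\pi/4$. Move the contour in $\cM(\zeta)$ to the line $s=u+\frac12$, where $u=\zeta+\ii y$ and $y\in\R$. Stirling's formula in the right half-plane reads
\[
\log\Gamma\big(u+\tfrac12\big)=u\log u-u+\tfrac12\log2\pi-\frac1{24u}+O(|u|^{-3}).
\]
It gives, uniformly in $y$,
\begin{equation}\label{saddle}
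\Gamma(s)^N\zeta^{-Ns}=\Big(\frac{2\pi}\zeta\Big)^{N/2}e^{-N\zeta}\exp\Big(N\varphi(y)-\frac N{24u}+O(N|\zeta|^{-3})\Big),\qquad\varphi(y)=u\log\frac u\zeta-\ii y .
\end{equation}
For bounded $y$ we have $\varphi(y)=-y^2/(2\zeta)+O(|\zeta|^{-2})$. Moreover $\re\varphi'(y)=\arg\zeta-\arg u$, and hence
\begin{equation}\label{decay}
\re\varphi(y)\le-c_0\min\big(y^2/|\zeta|,\,|y|\big),\qquad y\in\R,
\end{equation}
with an absolute constant $c_0>0$. The operator $D^r$ inserts a factor $s^r$ in the integral. So \eqref{saddle} and \eqref{decay} with $\zeta=q\omega_a$ prove (i).

For (ii), row operations allow us to replace $s^r$ by $(s-q-\frac12)^r$ in $\tau_{k,N}$. In column $a$, take $\zeta=q\omega_a$ and remove the factor $(2\pi/\zeta)^{N/2}e^{-N\zeta}$. As $N\to\infty$ with $q=bN$,
\[
s-q-\tfrac12=q(\omega_a-1)+\ii y\to\nu_a+\ii y,\qquad\nu_a=\ii\pi b(2a-k-1).
\]
By \eqref{saddle}, \eqref{decay} and dominated convergence, the entry $(r,a)$ converges, locally uniformly in $b$, to
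\[
\frac{e^{-1/(24b)}}{2\pi}\int_\R(\nu_a+\ii y)^re^{-y^2/(2b)}dy=e^{-1/(24b)}\sqrt{\frac b{2\pi}}\,P_r(\nu_a),
\]
where $P_r$ is a monic polynomial of degree $r$ which does not depend on $a$. We have $\det[P_r(\nu_a)]=\prod_{a<a'}(\nu_{a'}-\nu_a)$, a nonzero constant times $b^{k(k-1)/2}$. The determinant of the limiting entries is therefore $c_kb^{k^2/2}e^{-k/(24b)}$ with $c_k\ne0$.

The arguments of the $\omega_a$ are symmetric about zero, so the product of the removed factors is
\[
\Big(\frac{2\pi}q\Big)^{kN/2}e^{-kNq}\exp\Big(Nq\sum_{a=1}^k(1-\re\omega_a)\Big).
\]
The last exponent converges to $\frac12\pi^2b\sum_a(2a-k-1)^2=\frac16\pi^2k(k^2-1)b$. This proves (ii).
\end{proof}

\end{document}
```

Typographical correction: in the display defining the Wronskian in Section 4, `\t_{k,N}` should read `\tau_{k,N}`.
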